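\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\d{\partial}
\def\T{{\mathcal T}}
\def\L{{\mathcal L}}
\def\tO{\widetilde O}
\def\<{\langle}
\def\>{\rangle}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\rqs{\noindent{\it Remarks.} }
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial growth in a harmonic trap]{Generic polynomial growth of Sobolev norms for the Gross--Pitaevskii equation with harmonic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\R^3$ with isotropic harmonic potential, and with no other potential or forcing. For every $s>9$ there is $\alpha>0$ such that, for Baire generic data in $H^s\cap\mathcal F(H^s)$, the $H^s$ norm of the solution exceeds $|t|^\alpha$ along a sequence of times going to infinity. The growth is the cumulated effect of many weakly nonlinear focus crossings. The proof uses a linearly stable line of Gaussians for the resonant equation, and a stability estimate which tolerates an arbitrary large background.
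\end{abstract}
\maketitle

\section{Introduction}
We are interested in the large time behavior of the solutions to
\begin{equation}\label{eq:gp}
i\d_t u+\frac12\Delta u=\frac{|x|^2}{2}u+|u|^2u,\quad (t,x)\in\R\times\R^3,\qquad u_{\mid t=0}=u_0 .
\end{equation}
This is the standard model of a repulsive Bose--Einstein condensate in an isotropic trap. The natural spaces are $\Sigma^s=H^s\cap\mathcal F(H^s)$, with
$$\|f\|_{\Sigma^s}=\|f\|+\||\nabla|^sf\|+\||x|^sf\| ,$$
where $\|\cdot\|$ denotes the $L^2$ norm. Solutions are global and bounded in $\Sigma^1$.

Without the nonlinear term the flow is periodic up to a phase, so a wave which focuses once does so at every half period. Carles \cite{Ca} proved that in the critical semi-classical r\'egime each passage through the focus applies a nonlinear scattering operator. This describes any fixed number of passages. We ask what their effect is when this number goes to infinity. Do they carry energy to arbitrarily small scales, and how fast?

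\begin{theo}\label{th:main}
Let $s>9$. There exist $\alpha=\alpha(s)>0$ and a dense $G_\delta$ subset of $\Sigma^s(\R^3)$ such that, for every $u_0$ in this set, the solution of \eqref{eq:gp} satisfies
$$\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{|t|^\alpha}=\limsup_{t\to-\infty}\frac{\|u(t)\|_{H^s}}{|t|^\alpha}=+\infty .$$
\end{theo}

\rqs
\begin{itemize}
\item No size condition is imposed. Polynomially growing solutions start arbitrarily close in $\Sigma^s$ to any given datum, in particular to zero and to the ground states.
\item Our exponent $\alpha$ is very small, and we do not expect it, or the threshold $9$, to be sharp. The proof gives neither a true limit, nor Schwartz data, nor the two-dimensional case.
\end{itemize}

Whether Sobolev norms can be unbounded, and at what rate, was asked for the torus by Bourgain \cite{Bo}. There, finite but arbitrarily large growth was obtained in \cite{CKSTT,GK}, and infinite cascades are constructed in the recent preprint \cite{Chen}. Unbounded orbits on waveguides were found in \cite{HPTV}.

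With a harmonic potential, polynomial \emph{upper} bounds are due to Planchon, Tzvetkov and Visciglia \cite{PTV} in dimension two, and to Song, Zhang and Zheng \cite{SZZ} in dimensions two and three. The first of these papers asks for an unbounded solution. The closest lower bounds we have found in the literature are logarithmic, and they require an additional time-dependent potential. They are due to Faou and Rapha\"el \cite{FR} for the linear equation and to Chabert \cite{Chab} for the cubic one, both in dimension two. Theorem~\ref{th:main} shows that for \eqref{eq:gp} no sub-polynomial upper bound holds on any open set of data.

The proof goes as follows. Suppose that all solutions issued from some ball grow more slowly than a small power of $t$. To the center of this ball we add a small wave which focuses, as in \cite{Ca}, at a point very far from the origin. Most of its rays never meet the bulk of the solution. Near that point, the successive focus crossings are therefore governed by a resonant equation, up to an error which is small in a weak sense only. For this equation, a two-dimensional Gaussian extended along the third direction is linearly stable, and it raises the frequency of a weaker wave by a power of the time.

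The main difficulty is that the rest of the solution is unknown, and may send to the same frequencies a larger mass than the one we added. A Gronwall argument would then control a logarithmic time only. In dimension three, however, the dispersive decay is integrable. We use this to show that the unknown part cannot concentrate near our focal point for a polynomially long time.

Several ingredients come from earlier work. The scaling and the vector fields are those of \cite{Ca}. The resonant equation was introduced in \cite{FGH}, related to the harmonic oscillator in \cite{GHT,HT}, and studied in higher dimensions in \cite{BGHS}. Its Gaussian solution in dimension two is found in \cite{FGH}, and the computation in Lemma~\ref{lem:gauss}(ii) is a variant of one in \cite{Fo}. Baire's theorem was used to produce unbounded orbits in \cite{Ha,GG}. Acceleration by a potential oscillating in resonance with the trap is the mechanism behind linear results such as \cite{Ma}. Here that potential is created by the solution itself.

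Section~\ref{sec:lin} deals with the linear equation. In Sect.~\ref{sec:nl} we derive the resonant equation, and in Sect.~\ref{sec:stab} we prove the stability estimate. A growing resonant solution is built in Sect.~\ref{sec:growth}, and Theorem~\ref{th:main} is proved in Sect.~\ref{sec:proof}.

Throughout, $s>9$ is fixed, $U_0(t)=e^{it\Delta/2}$, and the scalar product $\<\cdot,\cdot\>$ is linear in its first argument. We fix $\chi_0\in C_0^\infty(B(0,1))$, with values in $[0,1]$ and equal to $1$ on $B(0,1/2)$.

\section{Focusing waves for the linear equation}\label{sec:lin}
Let $U^\eps(t)=\exp\big(-\frac{it}{2\eps}(-\eps^2\Delta+|x|^2)\big)$. Mehler's formula gives
\begin{gather*}
\|U^\eps(t)\|_{L^1\to L^\infty}\le (2\pi\eps|\sin t|)^{-3/2},\qquad U^\eps(\pi)f(x)=e^{-3i\pi/2}f(-x),\\
U^\eps(-t)\,x\,U^\eps(t)=x\cos t-i\eps\sin t\,\nabla .
\end{gather*}
Let $x_0=(1,0,0)$. The \emph{focal form} $\psi$ of a function $u$ is defined by
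$$u(\eps t,x_0+\eps y)=\eps^{-3/2}e^{-it/2}\psi(t,y).$$
We write $\phi^\eps(x)=\eps^{-3/2}\phi((x-x_0)/\eps)$. The focal form $\Phi$ of $U^\eps(\cdot)\phi^\eps$ solves
$$i\d_t\Phi+\frac12\Delta\Phi=p^\eps\Phi,\qquad \Phi(0)=\phi,\qquad p^\eps(y)=\eps y_1+\frac{\eps^2}2|y|^2 .$$

We take $\eps=\rho^\nu$, where $\rho\to0$ and $\nu\ge5$ will be fixed later. The notation $\tO(X)$ stands for $O(\rho^{-C_0}X)$ with $C_0$ \emph{independent of $\nu$}. A \emph{test function} is a function $\phi$, depending on $\rho$, such that
\begin{equation}\label{eq:test}
\operatorname{supp}\widehat\phi\subset\{|\xi|\le1/\rho,\ |\xi_2|\ge\rho\},\qquad \|\d^\beta\widehat\phi\|\le C_\beta\,\rho^{-2-2|\beta|}\quad\text{for all }\beta .
\end{equation}
The support condition says that the rays $x_0\cos t+\xi\sin t$ avoid the origin. The estimates below are uniform for given constants $C_\beta$.

\begin{lem}\label{lem:lin}
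If $\phi$ is a test function and $|t|\le\pi/(2\eps)$, then
\begin{gather*}
\|\Phi(t)\|_{L^\infty}=\tO(|t|^{-3/2}),\qquad \|\Phi(t)-U_0(t)\phi\|=\tO(\eps\<t\>^3),\\
\|\Phi(t)\|_{L^2(|x_0+\eps y|\le\rho^3)}=O(\rho^\infty).
\end{gather*}
\end{lem}
\begin{proof}
Every Schwartz seminorm of $\phi$ is $\tO(1)$. So the first estimate follows from Mehler's formula, and the second from Duhamel's formula.

For the third, put $\theta=\eps t$ and $q(\xi)=x_0\cos\theta+\xi\sin\theta$. On the support of $\widehat\phi$ we have $|q_1|\ge1/2$ if $|\sin\theta|\le\rho/4$, and $|q_2|\ge\rho^2/4$ otherwise. Choose $j\in\{1,2\}$ accordingly. Let $Y=q_j(-i\nabla)+\eps y_j\cos\theta$, and let $P$ be the spectral projector of $Y$ on $[-\rho^3,\rho^3]$. By the formula for $U^\eps(-\theta)xU^\eps(\theta)$, the norm to be estimated is at most $\|P\phi\|$. Now
$$\phi=Y(q_j^{-1}\phi)-\eps\cos\theta\,y_jq_j^{-1}\phi .$$
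Since $\eps\le\rho^5$, this gives $\|P\phi\|\le\rho(\|P\phi_1\|+\|P\phi_2\|)$, with $\phi_1=\rho^2q_j^{-1}\phi$ and $\phi_2=\rho^4y_jq_j^{-1}\phi$. These two functions satisfy \eqref{eq:test} with new constants. Iterating, $\|P\phi\|\le C_N\rho^{N-2}$ for every $N$.
\end{proof}

\section{The nonlinear case}\label{sec:nl}
\subsection{Existence results}
We use the classical theory in $\Sigma^1$ (see \cite[Sect.~9.2]{Caz} and \cite{Ca}). For $u_0\in\Sigma^1$, equation \eqref{eq:gp} has a unique global solution. It is bounded in $\Sigma^1$, and $u(t)$ depends continuously on $u_0$ in $\Sigma^1$. By Strichartz estimates, $u$ is bounded in $L^{8/3}(I;W^{1,4})\subset L^2(I;L^\infty)$, uniformly over the intervals $I$ of length $\pi/2$.

The space $\Sigma^s$ is the domain of $(-\Delta+|x|^2)^{s/2}$ (see \cite{DG}), so the linear flow is bounded on it. Moreover $\||u|^2u\|_{\Sigma^s}\le C\|u\|_{L^\infty}^2\|u\|_{\Sigma^s}$. Hence $u\in C(\R;\Sigma^s)$ if $u_0\in\Sigma^s$, and on $I=[t_0,t_0+\pi/2]$,
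\begin{equation}\label{eq:loc}
\sup_I\|u\|_{\Sigma^s}\le C\|u(t_0)\|_{\Sigma^s},
\end{equation}
where $C$ depends on $\|u_0\|_{\Sigma^1}$ but not on $t_0$.

\begin{lem}\label{lem:Hs}
With the same dependence of $C$, $\ \|u(t_0)\|_{\Sigma^s}\le C(1+\sup_I\|u\|_{H^s})^{3s}$.
\end{lem}
\begin{proof}
Let $X=\|u(t_0)\|_{\Sigma^s}$ and $S=1+\sup_I\|u\|_{H^s}$. The operator $U^1(\pi/2)$ is a multiple of the Fourier transform, so Duhamel's formula gives $X\le CS+C\int_I\||u|^2u\|_{\Sigma^s}$. Applying $\|v\|_{L^\infty}\le C\|v\|^{1/4}\|v\|_{H^2}^{3/4}$ on dyadic annuli, we get $\|\<x\>^{1/4}u\|_{L^\infty}\le CS^{3/4}$. By \eqref{eq:loc} and interpolation, $\|\<x\>^{s-1/2}u\|\le CX^{1-1/(2s)}$ on $I$. Therefore $X\le CS^3+CS^{3/2}X^{1-1/(2s)}$.
\end{proof}

\subsection{The resonant equation}
Define
$$\T(f_1,f_2,f_3)=\int_\R U_0(-t)\Big(U_0(t)f_1\,\overline{U_0(t)f_2}\,U_0(t)f_3\Big)dt,\qquad \T(f)=\T(f,f,f).$$
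Up to the factor $-i$, $\T(f)$ is the cubic term of the scattering operator of \cite{Ca}. The resonant equation is
\begin{equation}\label{eq:cr}
i\d_\tau W=\T(W).
\end{equation}
Its linearization at $W$ is $i\d_\tau r=\L_Wr$, with the $\R$-linear operator
$$\L_Wr=2\T(W,W,r)+\T(W,r,W).$$

The Strichartz estimate in $L^4_tL^3_y$ and Sobolev's inequality give, for any ordering of the arguments,
\begin{equation}\label{eq:tri}
\|\T(f_1,f_2,f_3)\|\le C\min\Big(\|f_1\|_{\dot H^{1/2}}\|f_2\|_{\dot H^{1/2}},\ \|U_0f_1\|_{L^4_tL^\infty_y}\|f_2\|\Big)\|f_3\| .
\end{equation}
The operators $\d_j$ and $iy_j$ act on $\T$ by Leibniz' rule. Thus $\T$ is bounded on $H^k$ for every integer $k\ge1$, and $\|\T(f)\|_X\le C\|f\|_{H^1}^2\|f\|_X$ for $X=H^k$ or $X=\Sigma^1$. The Hamiltonian $\|U_0W\|_{L^4_{t,y}}^4$ is invariant under phase rotations and under $U_0$, so $\|W\|$ and $\|\nabla W\|$ are conserved. Hence \eqref{eq:cr} is globally well posed in these spaces. Moreover $\d_jW$ and $iy_jW$ solve the linearized equation.

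We measure weak smallness by the seminorms
$$[f]_D=\sup\{|U_0(t)f(y)|\ :\ |t|\le D,\ |y|\le D\}.$$

\subsection{Crossing many foci}
Consider, for $0<h\le\sqrt\eps$,
\begin{equation}\label{eq:sc}
i\eps\d_tu^\eps+\frac{\eps^2}2\Delta u^\eps=\frac{|x|^2}2u^\eps+h\eps^3|u^\eps|^2u^\eps .
\end{equation}
The case $h=1$ would be the critical scaling of \cite{Ca}. Here each crossing is weakly nonlinear, and we follow about $1/h$ of them.

\begin{prop}\label{prop:foci}
There is $\nu=\nu(s)\geq 5$ such that the following holds for small $\rho$ and $\eps=\rho^\nu$. Let $1\le M,T\le\rho^{-1/20}$ and $\|f\|_{\Sigma^s}\le\rho^{-1/20}$. Let $u^\eps\in C(\R;\Sigma^s)$ solve \eqref{eq:sc}, with $u^\eps(0)-f^\eps$ supported in $\{|x|\le1/2\}$, and assume that
\begin{equation}\label{eq:apriori}
\eps^{s/2}\|u^\eps(t)\|+\||\eps\nabla|^su^\eps(t)\|+\||x|^su^\eps(t)\|\le M\quad\text{for }0\le t\le\pi T/h .
\end{equation}
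Then there is a piecewise constant map $w:[0,T]\to H^s$ such that $\|w(\tau)\|_{H^s}\le C(s)M$ and
\begin{equation}\label{eq:R}
R(\tau):=w(\tau)-f+i\int_0^\tau\T(w(\tau'))\,d\tau'
\end{equation}
satisfies $[R(\tau)]_{1/\rho}\le\rho^{1/4}$ on $[0,T]$.
\end{prop}
\begin{proof}
The operator $U^\eps(\pi)$ preserves both \eqref{eq:sc} and \eqref{eq:apriori}. Let $\psi_k$ be the focal form of $U^\eps(-k\pi)u^\eps(\cdot+k\pi)$. We consider it for $|t|\le\pi/(2\eps)$, within the time range of \eqref{eq:apriori}. Then
\begin{gather*}
i\d_t\psi_k+\frac12\Delta\psi_k=p^\eps\psi_k+h|\psi_k|^2\psi_k,\\
\eps^{s/2}\|\psi_k\|+\||\nabla|^s\psi_k\|+\||x_0+\eps y|^s\psi_k\|\le M .
\end{gather*}

\emph{Localization.} Let $\rho^3/2\le\sigma\le1/2$. Let $\vartheta(y)$ have uniformly bounded derivatives and be supported in $\{|x_0+\eps y|\ge\sigma\}$. We claim that
\begin{equation}\label{eq:far}
\|\vartheta\psi_k\|_{H^s}\le C\sigma^{-s}M .
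\end{equation}
Indeed, the part of $\psi_k$ at frequencies $|\xi|\gtrsim1$ is $O(M)$ in $H^s$. The other part is the convolution of $\psi_k$ with a Schwartz function. In this convolution, the restriction of $\psi_k$ to $\{|x_0+\eps y|\ge\sigma/2\}$ is $O(\sigma^{-s}M)$ in $L^2$. The remaining piece lies at distance at least $\eps^{-2/5}/4$ from the support of $\vartheta$, and contributes $O(\eps^\infty)M$.

Put $\chi(y)=\chi_0(\sqrt\eps\,y)$, $w_k=\chi\psi_k(0)$, and $w(\tau)=w_k$ for $kh\le\tau<(k+1)h$. By \eqref{eq:far}, $\|w\|_{H^s}\le CM$. Note that $w_0=\chi f$. On the support of $\chi$, the quantities $p^\eps$, $\nabla\chi$, $\Delta\chi$ and $h$ are $O(\sqrt\eps)$. So Duhamel's formula and \eqref{eq:far} give
\begin{equation}\label{eq:free}
\|\chi\psi_k(t)-U_0(t)w_k\|=\tO(|t|\sqrt\eps).
\end{equation}

\emph{One crossing.} Let $\phi$ be a test function and $J_k(t)=\<|\psi_k|^2\psi_k,\Phi\>(t)$. Then
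$$\frac d{dt}\<\psi_k,\Phi\>=-ihJ_k .$$
Since $\|\psi_k\|_{H^1}\le\eps^{-C}$, Lemma~\ref{lem:lin} shows that the region $|x_0+\eps y|\le\rho^3$ contributes $O(\rho^\infty)$ to $J_k$. Outside this region, $\psi_k$ is $\tO(1)$ in $L^2\cap L^\infty$, by \eqref{eq:far}.

Let $A=\eps^{-1/8}$. The first estimate of Lemma~\ref{lem:lin} gives $\int_{|t|\ge A}|J_k|=\tO(A^{-1/2})$. For $|t|\le A$, the second one gives
$$\|\Phi-\chi^3U_0(t)\phi\|=\tO(\eps A^3+\sqrt\eps A)=\tO(\eps^{3/8}).$$
With \eqref{eq:free}, we obtain for these times
$$J_k(t)=\<|U_0(t)w_k|^2U_0(t)w_k,U_0(t)\phi\>+\tO(\eps^{3/8}).$$
The main term here is $\tO(\<t\>^{-3/2})$ for all $t\in\R$. Therefore
\begin{equation}\label{eq:one}
\int_{|t|\le\pi/(2\eps)}J_k\,dt=\<\T(w_k),\phi\>+\tO(\eps^{1/16}),
\end{equation}
and the integral of $|J_k|$ over a half window is $\tO(1)$.

\emph{Summation.} We have $\<\psi_k(t),\Phi(t)\>=\<u^\eps,U^\eps(\cdot)\phi^\eps\>(k\pi+\eps t)$, so consecutive windows match at their endpoints. Also $\<\psi_k(0),\phi\>=\<w_k,\phi\>+O(\rho^\infty)$, because $\|(1-\chi)\phi\|=O(\rho^\infty)$, and $\|w_0-f\|=\tO(\sqrt\eps)$. Between the foci $0$ and $k$ there are two half windows and at most $T/h$ full ones. Multiplying \eqref{eq:one} by $h$ and summing, we find
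$$\<R(\tau),\phi\>=\tO(\eps^{1/16}).$$

Finally, let $|t|,|y|\le1/\rho$, and take $\widehat\phi=\vartheta_\rho(\xi)e^{-iy\cdot\xi+it|\xi|^2/2}$. Here $\vartheta_\rho$ is a smooth cut-off to the set in \eqref{eq:test}, equal to $1$ on $\{|\xi|\le1/(2\rho),\ |\xi_2|\ge2\rho\}$. This is a test function. We have $\|(1-\vartheta_\rho)\<\xi\>^{-2}\|\le C\rho^{1/2}$, and $\|R(\tau)\|_{H^2}\le C\rho^{-1/5}$ by \eqref{eq:R}. Hence
$$|U_0(t)R(\tau)(y)|\le C\rho^{3/10}+\tO(\eps^{1/16}).$$
It remains to choose $\nu$ large.
\end{proof}

\section{A general stability estimate}\label{sec:stab}
The error $R$ is not small in $L^2$, and it may be large in $H^s$. We show that it is nevertheless harmless for polynomially long times.

\begin{prop}\label{prop:stab}
Let $B$ be large enough and $0<T\le B$. Let $W$ solve \eqref{eq:cr} on $[0,T]$, with $\|W\|_{H^9}+\|yW\|\le B$. Assume that the propagator of $i\d_\tau r=\L_Wr$ has norm at most $B$ on $L^2$, for $0\le\tau'\le\tau\le T$. Let $w$ be piecewise constant with $\|w\|_{H^9}\le B$, and define $R$ by \eqref{eq:R} with $f=W(0)$. If $[R(\tau)]_{B^{4200}}\le B^{-600}$ on $[0,T]$, then
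$$\|\<y\>^{-2}(w-W)(\tau)\|\le B^{-2}\quad\text{on }[0,T].$$
\end{prop}

The key point is that the following bound is superlinear in $\mu$.

\begin{lem}\label{lem:super}
Let $B,D,\ell\ge1$ and $0<\mu\le1$. Assume that $\|f_j\|_{H^9}\le2B$ for $j=1,2,3$, and that two of these functions satisfy $[f_j]_{D+\ell}\le\mu$. Then
$$[\T(f_1,f_2,f_3)]_D\le CB^3\big(\mu^{26/21}+\ell^{-1/5}\big).$$
\end{lem}
\begin{proof}
Fix $|t|,|y|\le D$. Let $F_j=U_0(\cdot)f_j$ and $g=F_1\overline{F_2}F_3$. We have to bound $\int_\R U_0(t-t')g(t')(y)\,dt'$, and we use
\begin{equation}\label{eq:disp}
\|U_0(t)g\|_{L^\infty}\le C\min\big(\|g\|_{H^2},\ |t|^{-3/2}\|g\|_{L^1}\big).
\end{equation}
Put $\chi(t',y')=\mathbf 1_{|t'-t|\le\ell}\,\chi_0((y'-y)/\ell)$.

For the two small factors, $\|\chi F_j\|_{L^\infty}\le\mu$ and $\|\chi F_j\|_{W^{7,\infty}}\le CB$. By interpolation, $\|\chi F_j\|_{W^{k,\infty}}\le CB^{k/7}\mu^{1-k/7}$. Hence
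$$\|\chi^2g\|_{H^2}\le CB^3\mu^{12/7},\qquad\|\chi^2g\|_{L^1}\le CB^2\mu .$$
Splitting the integral at $|t-t'|=\mu^{-10/21}$, we see that $\chi^2g$ contributes at most $CB^3\mu^{26/21}$.

The rest $g'=(1-\chi^2)g$ is $O(B^3)$ in $L^1\cap H^3$. By \eqref{eq:disp}, the times $|t-t'|\ge\ell^{2/5}$ contribute at most $CB^3\ell^{-1/5}$. For the other times, $g'$ vanishes on the support of $\widetilde\chi=\chi_0(2(\cdot-y)/\ell)$. Commuting $\widetilde\chi$ with the free equation gives
$$\|\widetilde\chi\,U_0(t-t')g'\|_{H^2}\le C|t-t'|\,\ell^{-1}\|g'\|_{H^3}.$$
After integration, this is again at most $CB^3\ell^{-1/5}$.
\end{proof}

\begin{lem}\label{lem:LW}
If $\|W\|_{H^2}+\|yW\|\le B$ and $D\ge1$, then
$$\|\L_Wf\|\le CB^2\big([f]_D+D^{-1/6}\|f\|_{H^2}\big).$$
\end{lem}
\begin{proof}
We have $\|\L_Wf\|\le3\int\||U_0W|^2U_0f\|\,dt$. The Gagliardo--Nirenberg inequalities for $\nabla$ and for $y+it\nabla$ give $\|U_0(t)W\|_{L^4}^2\le CB^2\<t\>^{-3/2}$. This settles the region $|t|\le D^{1/3}$, $|y|\le D$, and the region $|t|\ge D^{1/3}$. In the remaining one we use
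$$\|U_0(t)W\|_{L^4(|y|\ge D)}^2\le\|U_0(t)W\|_{L^\infty}\,D^{-1}\|yU_0(t)W\|\le CB^2\<t\>D^{-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Write $r=w-W=r_1+r_2$, where
$$r_1=R-i\int_0^\tau\big(2\T(W,r,r)+\T(r,W,r)+\T(r)\big),\qquad r_2=-i\int_0^\tau\L_Wr .$$
Both $r_1$ and $r_2$ are $O(B^4)$ in $H^9$, and
\begin{equation}\label{eq:r2}
i\d_\tau r_2=\L_Wr_2+\L_Wr_1,\qquad r_2(0)=0 .
\end{equation}
Set $\mu=B^{-300}$, $\ell=\mu^{-10}$, $\tau_j=j\mu^2$ and $D_j=\mu^{-14}-j\ell$. For $j\le B\mu^{-2}+1$ we have $D_j\ge\mu^{-12}$. The assumption on $R$ reads $[R]_{D_0}\le\mu^2$. We prove by induction that
\begin{equation}\label{eq:ind}
[r(\tau)]_{D_j}\le\mu\quad\text{for }0\le\tau\le\min(\tau_j,T).
\end{equation}
For $j=0$ this holds because $r(0)=R(0)$.

Assume \eqref{eq:ind}, and let $\tau\le\min(\tau_{j+1},T)$. In the integral defining $r_1$, apply Lemma~\ref{lem:super} before time $\tau_j$, and the trivial bound $CB^3$ afterwards. This gives
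$$[r_1(\tau)]_{D_{j+1}}\le\mu^2+CB^4(\mu^{26/21}+\mu^2)+CB^3\mu^2\le CB^4\mu^{26/21}.$$
By Lemma~\ref{lem:LW}, \eqref{eq:r2} and the bound on the propagator, $\|r_2(\tau)\|\le CB^8\mu^{26/21}$. Next,
$$\|U_0(t)r_2\|_{L^\infty}\le C\|r_2\|^{5/6}\|r_2\|_{H^9}^{1/6}\le CB^8\mu^{65/63}.$$
Thus $[r(\tau)]_{D_{j+1}}\le CB^8\mu^{65/63}$. This is at most $\mu$ for large $B$, since $\mu^{2/63}\le B^{-9}$, and \eqref{eq:ind} follows.

In particular $|r(\tau,y)|\le\mu$ for $|y|\le\mu^{-12}$ and all $\tau\le T$. As $\<y\>^{-2}\in L^2$ and $\|r\|\le2B$, the proposition is proved.
\end{proof}

\section{Growth near a line of Gaussians}\label{sec:growth}
We now construct a solution to which Proposition~\ref{prop:stab} applies. Put $\gamma=(s-9)/6>0$.

\begin{prop}\label{prop:growth}
There are positive constants $\kappa,\kappa_1,c,C$, depending only on $s$, and arbitrarily large times $T$ with the following property. With $L=T^\kappa$, there exist a solution $W$ of \eqref{eq:cr}, with datum $f\in\mathcal S(\R^3)$, and $\phi\in\mathcal S(\R^3)$ such that
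$$\|f\|_{H^s}\le CL^{1/2},\qquad\|\phi\|_{H^{-s}}\le C,\qquad|\<W(T),\phi\>|\ge c\,T^\gamma L^{1/2}.$$
Moreover $\|f\|_{\Sigma^s}$, $\|\<y\>^2\phi\|$, $\sup_{[0,T]}(\|W\|_{H^9}+\|yW\|)$ and the $L^2$ norm of the linearized propagator on $[0,T]$ are at most $T^{\kappa_1}$.
\end{prop}

\subsection{The two-dimensional Gaussian}
In this subsection all functions are defined on $\R^2$. For $\varpi\in\R$, let $\T_\varpi$ be defined like $\T$, with the extra factor $e^{i\varpi t}$ in the integral. The $L^4$ Strichartz estimate and the decay $\|U_0(t)f\|_{L^6}\le C\<t\>^{-2/3}\|f\|_{\Sigma^1}$ give
\begin{equation}\label{eq:Tw}
\begin{aligned}
\|\T_\varpi(f_1,f_2,f_3)\|&\le C\prod\|f_j\|,\\
\|(\T_\varpi-\T_0)(f_1,f_2,f_3)\|&\le C|\varpi|^{7/8}\prod\|f_j\|_{\Sigma^1}.
\end{aligned}
\end{equation}
The operator $\T_0$ is also bounded on $\Sigma^1$. The equation $i\d_\tau v=\T_0(v)$ conserves $\|v\|$, $\|\nabla v\|$ and $\|yv\|$, see \cite{FGH}.

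Let $e_k=\pi^{-1/2}L_k(|y|^2)e^{-|y|^2/2}$, where $L_k$ is the $k$-th Laguerre polynomial. These functions form an orthonormal basis of the radial functions, and
\begin{equation}\label{eq:lag}
\begin{aligned}
\tfrac12(-\Delta+|y|^2)e_k&=(2k+1)e_k,\\
-\Delta e_k&=(2k+1)e_k+(k+1)e_{k+1}+ke_{k-1}.
\end{aligned}
\end{equation}
Let $G=e_0$ and $G_t=U_0(t)G=\pi^{-1/2}(1+it)^{-1}e^{-|y|^2/(2(1+it))}$. Since $|G_t|^2\le\<t\>^{-2}$,
\begin{equation}\label{eq:half}
\|(\T_\varpi-\T_0)(G,f,G)\|\le C|\varpi|^{1/2}\|f\| .
\end{equation}

\begin{lem}\label{lem:gauss}
{\rm(i)} The operator $\Gamma=4\T_0(G,G,\cdot)$ is self-adjoint, and $\Gamma e_k=\lambda_ke_k$ with $\lambda_k=2\binom{2k}k4^{-k}$. In particular $\T_0(G)=G/2$.

{\rm(ii)} For $\varpi\ge0$, $\ 2\T_\varpi(G,f,G)=e^{-\varpi}\<G,f\>G$.
\end{lem}
\begin{proof}
(i) We have $\<\Gamma f,g\>=4\iint|G_t|^2U_0f\,\overline{U_0g}$, so $\Gamma$ is self-adjoint and preserves radial functions. By the lens transform, $U_0$ may be replaced in this integral by the harmonic oscillator group, and $\R$ by $]-\pi/2,\pi/2[$. Hence
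$$\<\Gamma e_k,e_l\>=4\pi\delta_{kl}\int G^2e_k^2\,dy=4\delta_{kl}\int_0^\infty L_k(r)^2e^{-2r}dr .$$
The generating function of the $L_k$ gives $\sum a^kb^l\int_0^\infty L_kL_le^{-2r}dr=(2-a-b)^{-1}$, whence the value of $\lambda_k$.

(ii) The Fourier transform of $G_t^2$ at $P$ is $(1+it)^{-1}e^{-(1+it)|P|^2/4}$. By Plancherel's formula, $\<\T_\varpi(G,f,G),g\>$ is a constant multiple of
$$\iint e^{-|P|^2/4}\,\overline{\widehat f(P/2+p)\,\widehat g(P/2-p)}\ \Big(\int_\R\frac{e^{it(\varpi+|p|^2)}}{1+it}\,dt\Big)dp\,dP .$$
For $\varpi\ge0$ and $p\ne0$ the inner integral equals $2\pi e^{-\varpi-|p|^2}$. Since
$$|P|^2/4+|p|^2=\tfrac12\big(|P/2+p|^2+|P/2-p|^2\big),$$
we get a constant multiple of $e^{-\varpi}\<G,f\>\<G,g\>$. The constant is determined by (i).
\end{proof}

From now on $m$ is a large integer, and
$$T=2\pi m/\lambda_m\sim(\pi m)^{3/2},\qquad\theta=T^{-3-\gamma}.$$
The next lemma gives a wave of frequency $O(1)$ which $e^{-iT\Gamma}$ sends to frequency $2\sqrt m$.

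\begin{lem}\label{lem:wave}
There exist $f_m,\phi_m$ in the span of $\{e_k:\ m/2\le k\le2m\}$ such that $\|f_m\|=1$ and
$$\|f_m\|_{H^s}+\|\phi_m\|+m^{s/2}\||\nabla|^{-s}\phi_m\|\le C,\qquad\<e^{-iT\Gamma}f_m,\phi_m\>\to1 .$$
\end{lem}
\begin{proof}
Fix a nonzero $\varphi\in C_0^\infty(]-1,1[)$, put $\varphi_k=\varphi((k-m)/\sqrt m)$, and let $f_m$ be $\sum(-1)^k\varphi_ke_k$ normalized in $L^2$. By \eqref{eq:lag}, applying $-\Delta$ replaces $\varphi_k$ by
$$-k(\varphi_{k+1}-2\varphi_k+\varphi_{k-1})-(\varphi_{k+1}-\varphi_k).$$
This sequence has the same form, with a profile which is bounded in $C_0^\infty$ uniformly in $m$. By iteration, $\|\Delta^jf_m\|\le C_j$ for all $j$.

Let $g=e^{-iT\Gamma}f_m=\sum g_ke_k$. We have $\lambda_k-\lambda_{k+1}=\lambda_k/(2k+2)$, so $T(\lambda_k-\lambda_{k+1})\to\pi$ uniformly for $|k-m|\le2\sqrt m$. This compensates the sign $(-1)^k$, and $\sum|g_{k+1}-g_k|^2\to0$. By \eqref{eq:lag}, $\|(-\Delta-4m)g\|=o(m)$.

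Take $\phi_m=(-\Delta/4m)^jg$ with $j=\lceil s/2\rceil$. The operator $\Delta/m$ is uniformly bounded on the span of $\{e_k:k\le2m\}$, so $\|\phi_m-g\|\to0$. Finally $\||\nabla|^{2j-s}g\|\le Cm^{j-s/2}$, by interpolation between $\|g\|$ and $\|\Delta g\|$.
\end{proof}

Let $v$ solve $i\d_\tau v=\T_0(v)$ with $v(0)=\sqrt2\,G+\theta f_m$. Write $v=e^{-i\tau}(\sqrt2\,G+\eta)$. By Lemma~\ref{lem:gauss},
$$i\d_\tau\eta=(\Gamma-1)\eta+\<G,\eta\>G+O(\|\eta\|^2+\|\eta\|^3).$$
The linear flow is unitary on $G^\perp$. On the line $\mathbb CG$ it is given by $i\d_\tau b=b+\bar b$, so its norm is $O(\<\tau\>)$. Since $\theta T^2\to0$, Duhamel's formula and a continuity argument give, on $[0,T]$,
\begin{equation}\label{eq:eta}
\|\eta(\tau)-\theta e^{-i\tau(\Gamma-1)}f_m\|\le C\theta^2T^2=o(\theta),\qquad\|\eta\|+\|\d_\tau\eta\|\le C\theta .
\end{equation}
Moreover $\theta\|f_m\|_{\Sigma^1}\le C\theta\sqrt m\le C$. By the conservation laws and the equation, $\|\d_\tau^jv\|_{\Sigma^1}\le C_j$ for all $j$.

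\subsection{Linear stability in three dimensions}
Write $y=(y',z)\in\R^2\times\R$. We expand functions in $z$ as $F=\int e^{i\zeta z}\widehat F(\zeta)\,d\zeta$, and put $|F|_1=\int\|\widehat F(\zeta)\|\,d\zeta$. Then
\begin{equation}\label{eq:slice}
\T(F_1,F_2,F_3)=\iiint e^{i(\zeta_1-\zeta_2+\zeta_3)z}\,\T_\varpi\big(\widehat F_1(\zeta_1),\widehat F_2(\zeta_2),\widehat F_3(\zeta_3)\big)\,d\zeta_1d\zeta_2d\zeta_3,
\end{equation}
where $\varpi=(\zeta_1-\zeta_2)(\zeta_3-\zeta_2)$. By \eqref{eq:Tw} and Young's inequality, for any ordering of the arguments,
\begin{equation}\label{eq:wiener}
\|\T(F_1,F_2,F_3)\|\le C|F_1|_1|F_2|_1\|F_3\| .
\end{equation}

Let $L=T^\kappa$. Until $\kappa$ is fixed, the exponents $C$ in $T^C$ do not depend on it. Call $F$ \emph{slow} in a Hilbert space $X$ if it is supported in $|z|\le2L$ and $\|\d_z^jF\|_X\le C_j(T/L)^j$ for all $j$. The inequality $\|\widehat F\|_{L^1}\le C\|F\|_{L^2}^{1/2}\|\d_zF\|_{L^2}^{1/2}$ and interpolation then give, for real $0\le j\le2$,
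\begin{equation}\label{eq:slow}
\int|\zeta|^j\|\widehat F\|_X\,d\zeta\le CT^{j+1/2}L^{-j},\qquad\big\||\zeta|^j\widehat F\big\|_{L^2(X)}\le CT^jL^{1/2-j}.
\end{equation}

Fix $a_0\in C_0^\infty(]-2,2[)$ with values in $[0,1]$ and equal to $1$ on $[-1,1]$. Put
$$a(z)=a_0(z/L),\qquad A(\tau,z)=a\,e^{-i\tau a^2},\qquad W_0=\sqrt2\,A(\tau,z)\,G(y').$$
For $0\le\tau\le T$, the function $A$ is slow.

\begin{lem}\label{lem:line}
If $\kappa$ is large enough, the propagator of $i\d_\tau r=\L_{W_0}r$ has norm at most $CT$ on $L^2$, for $0\le\tau'\le\tau\le T$.
\end{lem}
\begin{proof}
We have $\L_{W_0}=S+\mathcal C$, where $S=2\T(W_0,W_0,\cdot)$ is bounded and self-adjoint, and $\mathcal C=\T(W_0,\cdot,W_0)$. Let $\mathsf m=e^{\d_z^2}$, and let $b(z)=\int r\,G\,dy'$. We claim that
\begin{align}
\|\mathcal Cr-A^2(\mathsf m\bar b)\,G\|&\le T^CL^{-1}\|r\|,\label{eq:C}\\
\|S(\beta G)-2a^2\beta G\|&\le T^CL^{-1/2}\|\beta\|_{H^1(\R)}\quad\text{for all }\beta=\beta(z).\label{eq:S}
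\end{align}

For \eqref{eq:C}, use \eqref{eq:slice}, where $\zeta_2$ is the frequency of $r$. Put $d=|\zeta_1|+|\zeta_3|$. The operators $\T_\varpi(G,\cdot,G)$ and $\T_{\zeta_2^2}(G,\cdot,G)$ differ by $O(d)$ in norm. If $|\zeta_2|\le2d$ this follows from \eqref{eq:half}. If $|\zeta_2|>2d$, then $\varpi\ge\zeta_2^2/4$, and it follows from Lemma~\ref{lem:gauss}(ii). When $\varpi$ is replaced by $\zeta_2^2$, the same lemma turns \eqref{eq:slice} into $A^2(\mathsf m\bar b)G$. The error is bounded by Young's inequality and \eqref{eq:slow}.

For \eqref{eq:S}, $\zeta_3$ is the frequency of $\beta$. With $d=|\zeta_1|+|\zeta_2|$ we have $|\varpi|^{1/2}\le(d|\zeta_3|)^{1/2}+d$. We replace $\varpi$ by $0$, using \eqref{eq:half} and \eqref{eq:slow}, and recall that $4\T_0(G)=2G$.

Now let $r$ solve the linearized equation. Put $\widetilde b=e^{i\tau a^2}b=b_1+ib_2$, with $b_1,b_2$ real, and define
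$$\mathcal E=(1+T^{-2})\|r\|^2+\re\int\widetilde b\,\mathsf m\widetilde b\,dz,\qquad q=\im\int a^2\,\widetilde b\,\mathsf m\widetilde b\,dz .$$
The last term of $\mathcal E$ is $\<\mathsf mb_1,b_1\>-\<\mathsf mb_2,b_2\>$. Since $0\le\mathsf m\le1$ and $\|b\|\le\|r\|$,
$$\|b_1\|^2+T^{-2}\|r\|^2\le\mathcal E\le3\|r\|^2,\qquad|q|\le2\|b_1\|\|b_2\|\le2T\mathcal E .$$

Write $\simeq$ for equality up to $O(T^CL^{-1/2}\|r\|^2)$. The commutator of $\mathsf m$ with $e^{\pm i\tau a^2}$ has norm $O(T/L)$. So \eqref{eq:C} gives
$$\frac d{d\tau}\|r\|^2=2\im\<\mathcal Cr,r\>\simeq-2q .$$
Next, $\d_\tau\widetilde b=ia^2\widetilde b-ie^{i\tau a^2}\int(Sr+\mathcal Cr)G\,dy'$. We multiply by $\mathsf m\widetilde b$ and integrate in $z$. The term in $S$ becomes $-i\<r,S(\beta G)\>$, where $\beta=e^{-i\tau a^2}\overline{\mathsf m\widetilde b}$ satisfies $\|\beta\|_{H^1}\le C\|r\|$. By \eqref{eq:C} and \eqref{eq:S},
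$$\frac d{d\tau}\re\int\widetilde b\,\mathsf m\widetilde b\simeq2\re\Big(i\int a^2\widetilde b\,\mathsf m\widetilde b-2i\int a^2\widetilde b\,\mathsf m\widetilde b-i\int a^2|\mathsf m\widetilde b|^2\Big)=2q .$$
Thus $\frac d{d\tau}\mathcal E\simeq-2T^{-2}q$. For $\kappa$ large we get $|\frac d{d\tau}\mathcal E|\le5T^{-1}\mathcal E$, and the lemma follows from Gronwall's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:growth}}
Define
$$W_1(\tau,y',z)=a(z)\,v\big(a(z)^2\tau,y'\big),\qquad f=W_1(0),$$
and let $W$ be the solution of \eqref{eq:cr} with datum $f$. By Lemma~\ref{lem:wave}, $\|f\|_{H^s}\le CL^{1/2}$, and $\|f\|_{\Sigma^s}$ is bounded by a power of $T$.

\emph{The approximate solution.} For each $z$, $W_1$ solves $i\d_\tau W_1=\T_0(W_1)$. It is slow in $\Sigma^1(\R^2)$. By \eqref{eq:slice}, \eqref{eq:Tw}, \eqref{eq:slow} and Young's inequality,
\begin{equation}\label{eq:res}
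\|i\d_\tau W_1-\T(W_1)\|\le T^CL^{1/2-7/4}=T^CL^{-5/4}.
\end{equation}
In dimension two, $\|U_0g\|_{L^4_tL^\infty}\le C\|g\|_{H^1}$. So \eqref{eq:slow} also gives $\|U_0W_1\|_{L^4_tL^\infty_y}\le CT^{1/2}$.

We have $W_1-W_0=A\,\eta(a^2\tau)$. By \eqref{eq:eta}, $\theta^{-1}(W_1-W_0)$ is slow in $L^2(\R^2)$, and so is $W_0$. Then \eqref{eq:wiener} and \eqref{eq:slow} yield
$$\|\L_{W_1}-\L_{W_0}\|_{L^2\to L^2}\le C\theta T=CT^{-2-\gamma}.$$
By Duhamel's formula, the bound of Lemma~\ref{lem:line} survives, with twice the constant, any perturbation of $\L_{W_0}$ of norm $o(T^{-2})$. In particular it holds for $\L_{W_1}$.

\emph{The exact solution.} Let $d=W-W_1$. By the conservation laws for $W$ and the bounds on $v$, $\|d\|_{H^1}\le CL^{1/2}$. Hence $\|d\|_{\dot H^{1/2}}^2\le CL^{1/2}\|d\|$, and \eqref{eq:tri} gives
$$\|\T(W)-\T(W_1)-\L_{W_1}d\|\le CL^{1/2}\|d\|^2,\qquad\|\L_W-\L_{W_1}\|_{L^2\to L^2}\le CL^{1/2}\|d\| .$$
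With \eqref{eq:res}, the quantity $\omega(\tau)=\sup_{[0,\tau]}\|d\|$ satisfies
$$\omega\le CT^2\big(T^CL^{-5/4}+L^{1/2}\omega^2\big),\qquad\omega(0)=0 .$$
We now fix $\kappa$ large, and in particular $\kappa>4+\gamma$. By continuity, $\|d\|\le L^{-1}$ on $[0,T]$. It follows that $\|\L_W-\L_{W_1}\|=o(T^{-2})$, so the propagator linearized at $W$ has norm at most $CT$.

\emph{Polynomial bounds.} Since $iy_jW$ solves the linearized equation, $\|yW\|\le CT\|yf\|$. For $|\beta|=k\ge2$, $\d^\beta W$ solves the linearized equation with a source. This source is a sum of terms $\T(\d^{\beta_1}W,\d^{\beta_2}W,\d^{\beta_3}W)$ with $\beta_1+\beta_2+\beta_3=\beta$ and $|\beta_i|\le k-1$. In \eqref{eq:tri}, measure the factor of highest order in $L^2$. The source is then at most $C\|W\|_{H^{k-1}}^{5/2}\|W\|_{H^k}^{1/2}$. By induction on $k\le9$, $\sup_{[0,T]}\|W\|_{H^k}$ is bounded by a power of $T$.

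\emph{Growth.} Fix a nonnegative $\beta_0\in C_0^\infty(]-1,1[)$ with integral $1$, and set
$$\phi(y)=m^{s/2}L^{-1/2}\beta_0(z/L)\,\phi_m(y').$$
By Lemma~\ref{lem:wave}, $\|\phi\|_{H^{-s}}\le C$ and $\|\phi\|\le Cm^{s/2}$, and $\|\<y\>^2\phi\|$ is bounded by a power of $T$. On the support of $\phi$ we have $W_1=v$. Since $\phi_m\perp G$, \eqref{eq:eta} and Lemma~\ref{lem:wave} give $\<v(T),\phi_m\>=\theta(1+o(1))$. Therefore
$$\<W(T),\phi\>=m^{s/2}\big(L^{1/2}\theta(1+o(1))+O(L^{-1})\big).$$
Finally $m^{s/2}\theta\ge cT^{s/3-3-\gamma}=cT^\gamma$. \qed

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}
Let $\nu$ be given by Proposition~\ref{prop:foci}, and $\kappa,\kappa_1$ by Proposition~\ref{prop:growth}. For $T$ as in the latter, put
$$B=T^{\kappa_1+\kappa+\gamma+1},\qquad\rho=B^{-4200},\qquad\eps=\rho^\nu .$$
Define $\alpha_0>0$ by $\eps^{-s\alpha_0}=T^{\gamma/2}$. It depends only on $s$. For an integer $K\ge1$, let
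$$\mathcal B_K=\{u_0\in\Sigma^s\ :\ \|u(t)\|_{\Sigma^s}\le K\<t\>^{\alpha_0}\text{ for all }t\ge0\}.$$
This set is closed, because the flow is continuous on $\Sigma^1$ and the $\Sigma^s$ norm is lower semicontinuous there. We show that its interior is empty.

Otherwise $\mathcal B_K$ contains a ball of radius $\delta\le1$ centered at some $u_*\in C_0^\infty(\R^3)$. Take $f,W,\phi$ from Proposition~\ref{prop:growth}, with $T$ large. Let $\Lambda=C_1\delta^{-1}L^{1/2}$, and consider the datum
$$u_0(x)=u_*(x)+\Lambda^{-1}\eps^{s/2+3/4}f^\eps(\sqrt\eps\,x).$$
By scaling,
$$\|u_0-u_*\|_{\Sigma^s}=\Lambda^{-1}\big(\eps^{s/2}\|f\|+\||\nabla|^sf\|+\||x_0+\eps y|^sf\|\big)\le C\Lambda^{-1}L^{1/2}.$$
So $u_0\in\mathcal B_K$ if $C_1=C_1(s)$ is large enough.

The function $u^\eps(t,x)=\Lambda\eps^{-s/2-3/4}u(t,x/\sqrt\eps)$ solves \eqref{eq:sc} with $h=\Lambda^{-2}\eps^{s-1/2}\le\sqrt\eps$. The difference $u^\eps(0)-f^\eps$ is supported in $|x|=O(\sqrt\eps)$. The left-hand side of \eqref{eq:apriori} equals $\Lambda\|u(t)\|_{\Sigma^s}$, and $\pi T/h\le\eps^{-s}$. Hence \eqref{eq:apriori} holds with
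$$M=C\Lambda K\,T^{\gamma/2}=o(B).$$

Proposition~\ref{prop:foci} provides $w$ with $\|w\|_{H^s}\le CM\le B$ and $[R]_{B^{4200}}\le B^{-1050}$. Proposition~\ref{prop:stab} then applies to $w$ and $W$, and gives
$$|\<w(T)-W(T),\phi\>|\le B^{-2}\|\<y\>^2\phi\|\le1 .$$
Consequently
$$c\,T^\gamma L^{1/2}-1\le|\<w(T),\phi\>|\le CM\le C\delta^{-1}K\,T^{\gamma/2}L^{1/2},$$
which is false for large $T$.

Thus each $\mathcal B_K$ is nowhere dense, and by Baire's theorem the complement of $\bigcup_K\mathcal B_K$ is a dense $G_\delta$ set. Let $u_0$ belong to it, and put $\alpha=\alpha_0/(3s)$. If $\limsup_{t\to+\infty}t^{-\alpha}\|u(t)\|_{H^s}$ were finite, Lemma~\ref{lem:Hs} would place $u_0$ in some $\mathcal B_K$. This proves the statement for $t\to+\infty$. Since $\bar u(-t)$ also solves \eqref{eq:gp}, it remains to intersect this set with its image under complex conjugation. \qed

\begin{thebibliography}{99}
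\bibitem{Bo} J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal. (2000), Special Volume, Part I, 32--56.
\bibitem{BGHS} T.~Buckmaster, P.~Germain, Z.~Hani, J.~Shatah, \emph{Analysis of (CR) in higher dimension}, Int. Math. Res. Not. (2019).
\bibitem{Ca} R.~Carles, \emph{Semi-classical Schr\"odinger equations with harmonic potential and nonlinear perturbation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{20} (2003); arXiv:math/0702656.
\bibitem{Caz} T.~Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{Chab} Chabert, \emph{A weakly turbulent solution to the cubic nonlinear harmonic oscillator on $\R^2$ perturbed by a real smooth potential decaying to zero at infinity}, Comm. Partial Differential Equations (2024), 185--216; arXiv:2306.11524.
\bibitem{Chen} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
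\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010).
\bibitem{DG} J.~Dziuba\'nski, P.~G{\l}owacki, \emph{Sobolev spaces related to Schr\"odinger operators with polynomial potentials}, Math. Z. \textbf{262} (2009).
\bibitem{FGH} E.~Faou, P.~Germain, Z.~Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{29} (2016).
\bibitem{FR} E.~Faou, P.~Rapha\"el, \emph{On weakly turbulent solutions to the perturbed linear harmonic oscillator}, arXiv:2006.08206.
\bibitem{Fo} D.~Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. \textbf{9} (2007).
\bibitem{GG} P.~G\'erard, S.~Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).
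\bibitem{GHT} P.~Germain, Z.~Hani, L.~Thomann, \emph{On the continuous resonant equation for NLS. I. Deterministic analysis}, J. Math. Pures Appl. \textbf{105} (2016).
\bibitem{GK} M.~Guardia, V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015).
\bibitem{Ha} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. \textbf{211} (2014).
\bibitem{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov, N.~Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi \textbf{3} (2015).
\bibitem{HT} Z.~Hani, L.~Thomann, \emph{Asymptotic behavior of the nonlinear Schr\"odinger equation with harmonic trapping}, Comm. Pure Appl. Math. \textbf{69} (2016).
\bibitem{Ma} A.~Maspero, \emph{Generic transporters for the linear time dependent quantum harmonic oscillator on $\R$}, arXiv:2202.07974.
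\bibitem{PTV} F.~Planchon, N.~Tzvetkov, N.~Visciglia, \emph{Growth of Sobolev norms for 2d NLS with harmonic potential}, Rev. Mat. Iberoam. \textbf{39} (2023), 1405--1436.
\bibitem{SZZ} Y.~Song, R.~Zhang, J.~Zheng, \emph{On growth of Sobolev norms for cubic Schr\"odinger equation with harmonic potential in dimensions $d=2,3$}, arXiv:2506.17731.
\end{thebibliography}
\end{document}
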